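\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\dc}{d_{\CC}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Counting pseudo-Anosov elements in normal subgroups of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Order the elements of a subgroup of the mapping class group by the distance they move a point of Teichm\"uller space. We show that pseudo-Anosov elements are exponentially generic in the Torelli group, and in every other infinite normal subgroup. We also show that the number of closed geodesics in moduli space with monodromy in such a subgroup has exponential growth rate equal to the critical exponent of the subgroup. On the other hand, we construct a finitely generated non-elementary subgroup in which pseudo-Anosov elements are not generic. So a question of Yang has a positive answer for normal subgroups, and a negative answer in general.

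Subject code: 20F65, 30F60, 37D40, 57K20.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\G$ be the mapping class group of a closed orientable surface $S$ of genus $g \ge 2$, and fix a point $o$ in the Teichm\"uller space $\T$, with the Teichm\"uller metric $d$. For $\g \in \G$ and $X \subset \G$ we write
\[ |\g| = d(o, \g o), \qquad X_r = \{ \g \in X : |\g| \le r \}, \qquad \delta(X) = \limsup_{r \to \infty} \tfrac{1}{r} \log \# X_r. \]
By a theorem of Athreya, Bufetov, Eskin and Mirzakhani \cite{abem}, $\# \G_r$ is asymptotic to a constant multiple of $e^{hr}$, where $h = 6g-6$. Maher \cite{maher} proved that the proportion of pseudo-Anosov elements in $\G_r$ tends to one, and Yang \cite{yang2} proved that it does so exponentially fast. These results do not determine what happens inside a subgroup $H$ of infinite index.

Yang \cite[Section 1.1]{yang2} asked whether contracting elements are generic in every non-elementary proper action which has one. For a subgroup $H < \G$ containing two independent pseudo-Anosov elements, this asks whether the proportion of pseudo-Anosov elements in $H_r$ tends to one. He showed that it does if $\# H_r$ is comparable to $e^{\delta(H) r}$. We answer the question for all normal subgroups, with no hypothesis on their growth. Write $\tau(\g)$ for the stable translation length of $\g$ on the curve graph, which is positive exactly when $\g$ is pseudo-Anosov.

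\begin{theorem} \label{thm:generic}
Let $N$ be an infinite normal subgroup of $\G$, and let $X$ be a coset of $N$. There is a $\kappa > 0$ such that for all sufficiently large $r$,
\[ \frac{ \# \{ \g \in X_r : \tau(\g) \le \kappa r \} }{ \# X_r } \le e^{-\kappa r}. \]
\end{theorem}

This applies to the Torelli group, to each term of the Johnson filtration, and to the set of mapping classes with any prescribed action on homology. The main step is to show that the thin part of $\T$ does not dominate the count. We say that a point of $\T$ is \emph{$\e$-thin} if it has a closed geodesic of hyperbolic length at most $\e$, and \emph{$\e$-thick} otherwise.

\begin{theorem} \label{thm:recurrence}
Let $N$ and $X$ be as above. For every $\theta > 0$ there are $\e, \kappa > 0$ such that, for large $r$, the proportion of $\g \in X_r$ for which the geodesic $[o, \g o]$ spends time at least $\theta r$ in the $\e$-thin part is at most $e^{-\kappa r}$.
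\end{theorem}

We may also count closed geodesics. Let $c_N(r)$ be the number of $\G$-conjugacy classes of pseudo-Anosov elements of $N$ with dilatation at most $e^r$. These correspond to the closed geodesics of length at most $r$ in moduli space which lift to closed geodesics in $N \backslash \T$. We do not require them to meet a fixed compact set.

\begin{theorem} \label{thm:closed}
For every infinite normal subgroup $N$ of $\G$,
\[ \lim_{r \to \infty} \tfrac{1}{r} \log c_N(r) = \lim_{r \to \infty} \tfrac{1}{r} \log \# N_r = \delta(N). \]
\end{theorem}

All terms of the Johnson filtration have nilpotent quotients in the Torelli group, and so have the same exponent $\delta$, see Coulon \cite{coulon}, or Lemma \ref{lem:kesten} and Proposition \ref{prop:exponent} below. Their pseudo-Anosov conjugacy classes therefore all grow at the same exponential rate, although the least dilatation tends to infinity along the filtration \cite{flm}.

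Finally, the hypothesis of normality cannot be dropped from Theorem \ref{thm:generic}, and the general answer to Yang's question is negative.

\begin{theorem} \label{thm:example}
There is a finitely generated subgroup $H < \G$, containing two independent pseudo-Anosov elements, such that
\[ \limsup_{r \to \infty} \frac{ \# \{ \g \in H_r : \g \text{ is reducible} \} }{ \# H_r } > 0. \]
\end{theorem}

Pseudo-Anosov elements were known to be generic in the Torelli group in two other senses. For random walks this is due to Maher \cite{maher2}, Malestein and Souto \cite{ms}, and Lubotzky and Meiri \cite{lm}. For balls in a word metric on the Torelli group itself, see Choi \cite{choi} and Ding and Yang \cite{dy}. In the Teichm\"uller metric, earlier counting results for subgroups assume a finiteness condition, such as statistical convex cocompactness or purely exponential growth \cite{yang1, yang2}, or finiteness of the Bowen--Margulis measure \cite{gm}. No such condition is available for an infinite regular cover of moduli space. For $N = \G$, Theorems \ref{thm:recurrence} and \ref{thm:closed} go back to Eskin and Mirzakhani \cite{em}, who found the exact asymptotics of $c_\G(r)$. For general $N$ we obtain growth rates only, and we do not compute $\delta(N)$.

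In Section \ref{sec:operators} we define a growth rate in terms of operator norms, and in Section \ref{sec:thin} we show that the thin part has a strictly smaller rate. We prove the first three theorems in Section \ref{sec:asymptotics}, and Theorem \ref{thm:example} in Section \ref{sec:example}.

\subsection{Outline}

Eskin and Mirzakhani control excursions into the thin part by cutting a geodesic into pieces and counting each piece separately. Membership of $N$ is not a condition on the separate pieces, so we replace the number of points in a ball by the norm of the operator on $L^2(N \backslash \T)$ which integrates over balls. These norms are submultiplicative, and grow at some rate $\omega(N)$. Restricting to balls deep in the thin part gives a second rate $\omega_\infty(N)$, which is an operator version of the entropy at infinity of Schapira and Tapie \cite{st}. The heart of the paper is the inequality
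\[ \omega_\infty(N) < \omega(N). \]

We know neither side explicitly. We use Minsky's product regions, and the weight $\ell_\alpha^{-1/2}$ from \cite{em}, to bound $\omega_\infty(N)$ by a sum of rates attached to a multicurve $\sigma$. If $\sigma$ is chosen to be extremal, then the strict inequality already holds on each complementary subsurface. A typical path in the product region therefore has a definite density of times at which it is thick in all of these subsurfaces. We cut the path at a sparse set of such times, and insert pseudo-Anosov elements of $N$ at the cuts. This does not change the image in $\G / N$, and it turns each element of the stabilizer of $\sigma$ into exponentially many elements of $\G$ which are only slightly longer. The twisting about $\sigma$ has to be chosen afresh between the cuts, but this does not affect operator norms, as the group of twists is amenable. The use of operator norms and amenability comes from Kesten \cite{kesten}, and the gain from sparse insertions is the mechanism of his pattern theorem \cite{kesten2}. Our insertion lemma is a version of Yang's extension lemma \cite{yang1}.

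We then show that $\omega(N) = \delta(N)$, which gives Theorem \ref{thm:recurrence}. By work of Dowdall, Duchin and Masur \cite{ddm}, an element with a mostly thick geodesic and small translation length is conjugate to a much shorter element. Such elements are rare because $\delta(N) > h/2$. This last inequality is due to Arzhantseva and Cashen \cite{ac}, and also comes out of our argument.

The group in Theorem \ref{thm:example} is generated by a reducible subgroup whose Poincar\'e series converges at its critical exponent, together with a high power of a pseudo-Anosov element. This is the mechanism of the examples of Dal'bo, Otal and Peign\'e \cite{dop} in variable negative curvature.

\section{Averaging operators} \label{sec:operators}

In this section we define the rates $\omega$ and $\omega_\infty$, and show that a gap between them forces most paths to be mostly thick. We will need this for subsurfaces, so for now let $Y$ be any orientable surface of finite type and negative Euler characteristic, other than a thrice-punctured sphere. Let $\G = \G_Y$ be its pure mapping class group, and let $\T = \T(Y)$, with the metric $d = \frac12 \log K$ and a basepoint $o$. The group $\G$ acts properly, with finite kernel. Throughout the paper, $C$ denotes a positive constant whose value may change from line to line.

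We use three standard facts. First, hyperbolic lengths satisfy Wolpert's inequality $\ell_\alpha(y) \le e^{2 d(x,y)} \ell_\alpha(x)$. Second, by Mumford's theorem, the $\e$-thick part lies in a bounded neighbourhood of $\G o$. Third, if we give $\T$ its top-dimensional Hausdorff measure, then for all $x$ and $R$,
\begin{equation} \label{eq:volume}
\begin{gathered}
\operatorname{vol} B(x,1) \ge 1/C, \qquad \operatorname{vol} B(x,R) \le C e^{CR}, \\
\# \{ \g : \g o \in B(x,R) \} \le C e^{CR}.
\end{gathered}
\end{equation}
Indeed, the Bers embedding based at $x$ identifies $\T$ with a domain lying between two concentric balls of fixed radii in a normed space, and $d$ is the Kobayashi metric. So balls of a fixed small radius are uniformly bi-Lipschitz to Euclidean balls, and \eqref{eq:volume} follows as $\T$ is a geodesic space.

Let $\mathcal{X}$ be either $\T$, or a countable group with counting measure, acting on itself on the left. A \emph{kernel} is a non-negative measurable function $k$ on $\mathcal{X} \times \mathcal{X}$, acting on functions by $k \phi(x) = \int k(x,y) \phi(y) \, dy$. Products of kernels denote compositions of operators. If $k$ is invariant under a subgroup $\La$, then it acts on $\La$-invariant functions, and we write $\| k \|_\La$ for its norm on $L^2(\La \backslash \mathcal{X})$. This norm is monotone in $k$, and may be computed using non-negative functions. We will use Schur's test: if $k$ is symmetric, and $k \Psi \le \lambda \Psi$ for a finite positive $\La$-invariant function $\Psi$, then $\| k \|_\La \le \lambda$. The next lemma is a well known form of Kesten's theorem \cite{kesten}.

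\begin{lemma} \label{lem:kesten}
Let $\La$ be normal in $\La'$, and let $k$ be a $\La'$-invariant kernel. Then $\| k \|_\La \le \| k \|_{\La'}$, with equality if $\La' / \La$ is amenable.
\end{lemma}

\begin{proof}
After dividing by the kernel of the action, the group $Q = \La' / \La$ acts freely on $\La \backslash \mathcal{X}$ outside a null set. For non-negative $\phi, \psi \in L^2(\La \backslash \mathcal{X})$ we have
\[ \langle k \phi, \psi \rangle = \int_{\La' \backslash \mathcal{X}} \int_{\mathcal{X}} k(x,y) \sum_{q \in Q} \phi(qy) \psi(qx) \, dy \, dx. \]
The function $x \mapsto (\sum_q \phi(qx)^2)^{1/2}$ on $\La' \backslash \mathcal{X}$ has the same norm as $\phi$, so the Cauchy--Schwarz inequality for the sum gives the first claim.

If $Q$ is amenable, choose non-negative unit vectors $u_n \in \ell^2(Q)$ such that $\sum_q u_n(qa) u_n(qb) \to 1$ for all $a, b \in Q$, and a measurable equivariant map $j \colon \La \backslash \mathcal{X} \to Q$. Given non-negative $\phi, \psi \in L^2(\La' \backslash \mathcal{X})$, the functions $\phi \cdot (u_n \circ j)$ and $\psi \cdot (u_n \circ j)$ on $\La \backslash \mathcal{X}$ have the same norms as $\phi$ and $\psi$. Substituting them in the formula above, and applying Fatou's lemma, gives the reverse inequality.
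\end{proof}

Let $\sB_R$ be the characteristic function of $\{ (x,y) \in \T^2 : d(x,y) \le R \}$. Integrating over a unit ball centered on $[x,y]$ shows that $\sB_{R+R'+2} \le C \, \sB_{R+2} \sB_{R'+2}$, and $\| \sB_R \|_\La \le C e^{CR}$ by \eqref{eq:volume}. So for every $\La < \G$ there is a finite limit
\[ \omega(\La) = \lim_{R \to \infty} \tfrac{1}{R} \log \| \sB_R \|_\La. \]
Fix $\e_0 = \e_0(Y)$ small enough that curves of length at most $\e_0$ are disjoint, and that Theorem \ref{thm:minsky} below holds. Let $\sT_R(x,y)$ equal $\sB_R(x,y)$ if $x$ is $\e_0 e^{-2R}$-thin, and zero otherwise, and set
\[ \omega_\infty(\La) = \limsup_{R \to \infty} \tfrac{1}{R} \log \| \sT_R \|_\La. \]

We also need discrete operators. For a finite set $E \subset \G$, let $\sA_E(\g, \g') = 1_E(\g^{-1} \g')$, and write $\sA_R$ for $\sA_{\G_R}$. If $\La$ is normal, then $\sA_E$ acts on $\ell^2(\G / \La)$ by convolution, and the number of elements of $E$ in any one coset of $\La$ is a matrix coefficient, so is at most $\| \sA_E \|_\La$.

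\begin{lemma} \label{lem:discrete}
Let $k$ be a $\G$-invariant kernel on $\T$ with values in $\{0,1\}$, let $E \subset \G$ be finite, and let $\rho \ge 1$. The following hold, with $C$ independent of $k$, $E$ and $\rho$.
\begin{enumerate}
\item If $k = 1$ on $B(o,1) \times B(ao,1)$ for all $a \in E$, then $\| \sA_E \|_\La \le C \| k \|_\La$. In particular, $\| \sA_R \|_\La \le C \| \sB_{R+2} \|_\La$.
\item If $k$ vanishes outside the union of the sets $B(\g o, \rho) \times B(\g a o, \rho)$, for $\g \in \G$ and $a \in E$, then $\| k \|_\La \le C e^{C \rho} \| \sA_E \|_\La$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_\rho \phi(\g)$ be the integral of $\phi$ over $B(\g o, \rho)$. By \eqref{eq:volume} and the Cauchy--Schwarz inequality, $J_\rho \colon L^2(\La \backslash \T) \to \ell^2(\La \backslash \G)$ has norm at most $C e^{C \rho}$. In the first case $\sA_E \le C J_1 k J_1^*$, and in the second case $k \le J_\rho^* \sA_E J_\rho$, as kernels.
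\end{proof}

Let $\sB_R^{\theta, \e}$ be the characteristic function of the closed set of pairs $(x,y)$ which are joined by some $1$-Lipschitz path $z \colon [0,R] \to \T$ spending time at least $\theta R$ in the $\e$-thin part.

\begin{proposition} \label{prop:thin paths}
Suppose that $\omega_\infty(\La) < \omega(\La)$. For every $\theta > 0$ there are $\e, \kappa, C > 0$ such that $\| \sB_R^{\theta, \e} \|_\La \le C e^{(\omega(\La) - \kappa) R}$ for all $R > 0$.
\end{proposition}

\begin{proof}
Write $\omega = \omega(\La)$, choose $\omega'$ with $\omega_\infty(\La) < \omega' < \omega$, and set $\kappa = \theta(\omega - \omega')/2$. Let $C_0 \ge 1$ be such that unit balls have volume at least $1/C_0$. Fix $t$ so large that
\[ 2 C_0 \| \sB_{t+2} \|_\La \le e^{(\omega + \kappa) t}, \qquad 2 C_0 \| \sT_{t+2} \|_\La \le e^{(\omega' + \kappa) t}, \]
and set $\e = \e_0 e^{-4t-6}$ and $n = \lceil R/t \rceil$.

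Let $z$ be a path as in the definition of $\sB_R^{\theta,\e}$, extended to be constant after time $R$. There are at least $\theta R / t$ indices $0 \le i < n$ for which $z([it, (i+1)t])$ contains an $\e$-thin point. For these $i$, every point of $B(z(it), 1)$ is $\e_0 e^{-2(t+2)}$-thin, by Wolpert's inequality. Integrating over the balls $B(z(it),1)$, for $0 < i < n$, gives
\[ \sB_R^{\theta, \e} \le C_0^n \sum_I k_0^I k_1^I \cdots k_{n-1}^I. \]
Here $I$ runs over the subsets of $\{0, \ldots, n-1\}$ of size at least $\theta R / t$, and $k_i^I$ is $\sT_{t+2}$ if $i \in I$, and $\sB_{t+2}$ otherwise. There are at most $2^n$ terms, so the norm is at most $e^{(\omega + \kappa) n t - (\omega - \omega') \theta R} \le C e^{(\omega - \kappa) R}$.
\end{proof}

We now deduce that mostly thick paths between orbit points account for the full rate $\omega$.

\begin{lemma} \label{lem:thick paths}
Suppose that $\omega_\infty(\La) < \omega(\La)$, and let $0 < \theta < 1$. There is a $\rho$ with the following property. Let $E(R)$ be the set of $a \in \G$ for which some $1$-Lipschitz path $[0,R] \to \T$ from $o$ to $ao$ spends time at most $\theta R$ outside the $\rho$-neighbourhood of $\G o$. Then
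\[ \lim_{R \to \infty} \tfrac{1}{R} \log \| \sA_{E(R)} \|_\La = \lim_{R \to \infty} \tfrac{1}{R} \log \| \sA_R \|_\La = \omega(\La). \]
\end{lemma}

\begin{proof}
As $E(R) \subset \G_R$, the upper bounds follow from Lemma \ref{lem:discrete}(1). Let $\e_1$ be given by Proposition \ref{prop:thin paths} for $\theta/2$, and choose $\rho$ so that the $\e_1$-thick part lies within $\rho$ of $\G o$. Given $0 < \eta < \theta / 8$, choose $\e_2$ and $\rho_2$ in the same way, with $\eta$ in place of $\theta/2$.

Set $R' = (1 - 3 \eta) R$, and let $k$ be the characteristic function of the pairs with $d(x,y) \le R'$ at which both $\sB_{R'}^{\theta/2, \e_1}$ and $\sB_{R'}^{\eta, \e_2}$ vanish. By Proposition \ref{prop:thin paths}, $\| k \|_\La = e^{(\omega(\La) + o(1)) R'}$. If $k(x,y) = 1$, then any $1$-Lipschitz path $[0,R'] \to \T$ from $x$ to $y$ is $\e_2$-thick within time $\eta R'$ of each of its ends. So $x$ and $y$ lie within $\rho' = \eta R + \rho_2$ of orbit points $\g o$ and $\g a o$. Extend the path to these orbit points, and then let it wait at $\g a o$ until time $R$. For large $R$ we have $R' + 2 \rho' \le R$ and $\theta R/2 + 2 \rho' \le \theta R$, so $a \in E(R)$. Lemma \ref{lem:discrete}(2) now gives
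\[ \liminf_{R \to \infty} \tfrac{1}{R} \log \| \sA_{E(R)} \|_\La \ge (1 - 3 \eta) \omega(\La) - C \eta. \]
Neither $C$ nor $E(R)$ depends on $\eta$, so we may let $\eta$ tend to zero.
\end{proof}

\section{The thin part} \label{sec:thin}

The aim of this section is Proposition \ref{prop:gap}, which says that $\omega_\infty(N) < \omega(N)$ for every infinite normal subgroup $N$. We begin with an upper bound for $\omega_\infty$, still working on an arbitrary surface $Y$.

Let $\sigma$ be a non-empty multicurve on $Y$, with $|\sigma|$ components. We regard each component $Z$ of $Y \setminus \sigma$ as a punctured surface. Let $\G_\sigma < \G$ be the subgroup preserving each curve of $\sigma$ with its orientation. Restriction gives a surjection
\[ p = (p_Z) \colon \G_\sigma \to \prod_Z \G_Z, \]
whose kernel is the free abelian group generated by the Dehn twists about the curves of $\sigma$, see \cite[Section 3.6]{fm}. Let $U_\sigma \subset \T$ be the set on which all curves of $\sigma$ have length at most $\e_0$. For $x \in U_\sigma$, cut $x$ along the geodesics $\sigma$ and attach half-infinite flat cylinders, to obtain points $\pi_Z(x) \in \T(Z)$. The maps $\pi_Z$ are equivariant with respect to $p_Z$. Choose Fenchel--Nielsen coordinates for a pants decomposition containing $\sigma$, normalized so that the Dehn twist about $\alpha$ adds one to the twist coordinate $t_\alpha$. For $\alpha \in \sigma$ set $\pi_\alpha = t_\alpha + i / \ell_\alpha \in \HH$, where $\HH$ has the metric $|d \zeta| / (2 \operatorname{Im} \zeta)$.

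\begin{theorem}[Minsky \cite{minsky1}] \label{thm:minsky}
If $\e_0$ is sufficiently small, there is a constant $c$ such that for all $x, y \in U_\sigma$, the distance $d(x,y)$ differs by at most $c$ from the largest of the distances $d(\pi_Z x, \pi_Z y)$ and $d(\pi_\alpha x, \pi_\alpha y)$.
\end{theorem}

Minsky defines the projection to $\T(Z)$ by forgetting Fenchel--Nielsen coordinates. This is a uniformly bounded distance from $\pi_Z$, because a pair of pants with a cylinder attached to a short boundary curve is uniformly quasiconformal to the corresponding cusped pair of pants, by a map respecting the parametrizations of the other boundary curves \cite{bmms}. So the theorem holds for either projection.

Let $\La$ be a normal subgroup of $\G$. Let $\La_Z$ be the image under $p_Z$ of the group of elements of $\La$ supported in $Z$. This is a normal subgroup of $\G_Z$, and it does not depend on the curves of $\sigma$ which do not bound $Z$. Let $\La_Z^+ < \G_Z$ be the pre-image of the center of $\G_Z / \La_Z$. The commutator of an element of $\La \cap \G_\sigma$ with an element supported in $Z$ lies in $\La$ and is supported in $Z$, so
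\begin{equation} \label{eq:central}
p_Z(\La \cap \G_\sigma) \subset \La_Z^+.
\end{equation}
If $\beta$ is a curve in $Z$, and $W$ is a component of $Z \setminus \beta$, then every element of $(\La_Z)_W$ comes from an element of $\La \cap \G_{\sigma \cup \beta}$. So $\La_W \subset (\La_Z)_W \subset \La_W^+$, and Lemma \ref{lem:kesten} gives
\begin{equation} \label{eq:nested}
\omega(\La_Z^+) = \omega(\La_Z), \qquad \omega((\La_Z)_W) = \omega(\La_W).
\end{equation}
Each rate is computed in the Teichm\"uller space of the corresponding surface. For a pair of pants this space is a point of mass one, and the rate is zero. Define
\[ w_\La(\sigma) = |\sigma| + \sum_Z \omega(\La_Z). \]
As $\La$ is normal, $w_\La(\sigma)$ depends only on the $\G$-orbit of $\sigma$, and so takes only finitely many values.

\begin{lemma} \label{lem:upper}
If $\La$ is normal in $\G$, then $\omega_\infty(\La) \le \max_\alpha w_\La(\alpha)$, where $\alpha$ runs over the curves on $Y$.
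\end{lemma}

\begin{proof}
Fix an oriented curve $\alpha$, and let $k_\alpha$ be the restriction of $\sB_R$ to $U_\alpha \times U_\alpha$. Let $\T' = \prod_Z \T(Z)$, with the sup metric and the product measure, and let $\pi = (\pi_Z)$. Write $\sB'_R$ for the ball kernels on $\T'$, and let $\lambda$ be twice the norm of $\sB'_{R+c+2}$ on the quotient of $\T'$ by $\prod_Z \La_Z^+$. This operator is a tensor product, so by \eqref{eq:nested},
\[ \lambda = e^{(w_\La(\alpha) - 1 + o(1)) R}. \]
Take a positive $L^2$ function $\phi_0$ on this quotient, and set $\phi = \sum_{n \ge 0} \lambda^{-n} (\sB'_{R+c+2})^n \phi_0$. Then $\phi$ is positive and locally integrable on $\T'$, and $\sB'_{R+c+2} \phi \le \lambda \phi$. The function
\[ \Psi(x) = \ell_\alpha(x)^{-1/2} \, (\sB'_1 \phi)(\pi x) \]
on $U_\alpha$ is finite, positive, and invariant under $\La^+ = p^{-1}(\prod_Z \La_Z^+)$.

Up to a bounded factor, $\Psi(y)$ is the integral of $\phi(a) (\operatorname{Im} \zeta)^{1/2}$ over the unit ball about $(\pi y, \pi_\alpha y)$ in $\T' \times \HH$. By Theorem \ref{thm:minsky}, the set of $y$ for which this ball contains a given point $(a, \zeta)$ has diameter at most $c+2$, and so has bounded volume. Therefore
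\[ k_\alpha \Psi(x) \le C \, (\sB'_{R+c+1} \phi)(\pi x) \int_{B(\pi_\alpha x, R+c+1)} (\operatorname{Im} \zeta)^{1/2}. \]
For each $a \in B(\pi x, 1)$ we have $(\sB'_{R+c+1} \phi)(\pi x) \le (\sB'_{R+c+2} \phi)(a) \le \lambda \phi(a)$, and averaging over $a$ bounds this factor by $C \lambda (\sB'_1 \phi)(\pi x)$. The ball of radius $t$ about $i$ in $\HH$ lies between heights $e^{-2t}$ and $e^{2t}$, and has Euclidean width at most $C e^t v^{1/2}$ at height $v$. The area form is $du \, dv / 4v^2$, so after rescaling we see that the integral is at most $C (1+R) e^R \ell_\alpha(x)^{-1/2}$. We have shown that $k_\alpha \Psi \le C (1+R) e^R \lambda \Psi$.

By \eqref{eq:central}, $\La \cap \G_\alpha$ is a normal subgroup of $\La^+$, so Lemma \ref{lem:kesten} and Schur's test give
\[ \| k_\alpha \|_{\La \cap \G_\alpha} \le \| k_\alpha \|_{\La^+} \le e^{(w_\La(\alpha) + o(1)) R}. \]
The left hand side depends only on the $\G$-orbit of $\alpha$. Let $M$ be its largest value over the finitely many orbits. By Wolpert's inequality, $\sT_R \le \sum_\alpha k_\alpha$. Given non-negative $\psi, \psi' \in L^2(\La \backslash \T)$, let $\psi_\alpha$ and $\psi'_\alpha$ be the functions they induce on $(\La \cap \G_\alpha) \backslash U_\alpha$. Summing over representatives of the $\La$-orbits of oriented curves, we obtain
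\[ \langle \sT_R \psi, \psi' \rangle \le C \sum_\alpha \langle k_\alpha \psi_\alpha, \psi'_\alpha \rangle \le C M \sum_\alpha \| \psi_\alpha \| \, \| \psi'_\alpha \|. \]
Each point of $\T$ lies in a bounded number of the sets $U_\alpha$, so $\sum_\alpha \| \psi_\alpha \|^2 \le C \| \psi \|^2$, and similarly for $\psi'$. Therefore $\| \sT_R \|_\La \le CM$, as required.
\end{proof}

From now on $\G$ is the mapping class group of the closed surface $S$, and $N$ is an infinite normal subgroup. The curve graph $\CC$ is Gromov hyperbolic, and the elements of $\G$ acting loxodromically are the pseudo-Anosov elements \cite{mm}. The action is acylindrical \cite{bowditch}: for each $D$, the number of elements which move each of two sufficiently distant vertices by at most $D$ is uniformly bounded. The next lemma allows us to multiply elements without losing much information, and without changing the product in $\G / N$.

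\begin{lemma} \label{lem:insert}
Fix a vertex $v$ of $\CC$. There are a finite set $F \subset N$ and constants $K$ and $L_0$ such that the following hold for all $L \ge 1$.
\begin{enumerate}
\item To each sequence $b = (b_0, \ldots, b_m)$ in $\G$ we may assign an element
\[ \Phi(b) = b_0 f_1 b_1 \cdots f_m b_m, \qquad f_i \in F, \]
so that for each $m$, the map $\Phi$ is at most $(KL)^m$-to-one on the sequences with $\dc(v, b_i v) \le L$ for all $i$.
\item To each $\g$ with $\dc(v, \g v) \ge L_0$ we may assign a pseudo-Anosov element $f \g$, with $f \in F$, so that at most $KL$ of the elements $\g$ with $\dc(v, \g v) \le L$ are sent into any one conjugacy class.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $N$ contains a pseudo-Anosov element \cite{ivanov}, and so by taking conjugates it contains three with disjoint pairs of fixed points in the boundary of $\CC$. Let $F$ consist of their $n$-th powers. Write $(x|y)$ for the Gromov product based at $v$. For distinct $f, f' \in F$, the products $(fv | f'v)$ and $(f^{-1} v | f'^{-1} v)$ are bounded independently of $n$. By hyperbolicity, there is a $D$, independent of $n$, such that for any vertex $x$ at most one $f \in F$ has $(x | fv) > D$, and at most one has $(x | f^{-1} v) > D$. So for any $u, b \in \G$ we may choose $f = f(u,b) \in F$ with
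\begin{equation} \label{eq:aligned}
(u^{-1} v | f v) \le D, \qquad (f^{-1} v | b v) \le D.
\end{equation}
The constant $D'$ below depends only on $D$ and $S$. We take $n$ large enough in terms of $D$ and $D'$ that the local to global principle and acylindricity apply to segments $[v, fv]$.

For (1), let $\g = u f b$ with $f = f(u,b)$ and $\dc(v, bv) \le L$, and fix a geodesic $[v, \g v]$. By \eqref{eq:aligned} it has vertices $x$ and $y$ within $D'$ of $uv$ and $ufv$ respectively. Given $\g$, there are three possibilities for $f$, at most $L + D' + 1$ for $y$, and then a bounded number for $x$. If $u$ and $u'$ are both compatible with these choices, then $u^{-1} u'$ moves $v$ and $fv$ by at most $2D'$, so there are a bounded number of possibilities for $u$. The map $(u,b) \mapsto u f(u,b) b$ is therefore at most $KL$-to-one. Applying it $m$ times, starting from $u = b_0$, defines $\Phi$.

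For (2), take $f = f(\g, \g)$. The translates of $[v, fv] \cup [fv, f \g v]$ under the powers of $f \g$ form a path $\ell$, whose Gromov products at the corners are at most $D$, by \eqref{eq:aligned}. If $L_0$ is large, then $\ell$ is a quasigeodesic, with constants depending only on $D$ and $S$, and so $f \g$ is pseudo-Anosov. Suppose that $f' \g' = u^{-1} (f \g) u$ is another element obtained in this way, with path $\ell'$. Then $u \ell'$ is also invariant under $f \g$, so it lies within $D'$ of $\ell$, and $uv$ and $uf'v$ lie within $D'$ of vertices $x$ and $y$ of $\ell$. Multiplying $u$ on the left by a power of $f \g$, we may assume that $x$ lies in a fixed period of $\ell$. There are then at most $CL$ possibilities for $(f', x, y)$, and a bounded number of $u$ for each, by acylindricity. Finally, $u$ and $f'$ determine $\g'$.
\end{proof}

We can now prove the main estimate.

\begin{proposition} \label{prop:gap}
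Let $N$ be an infinite normal subgroup of $\G$. Then $\omega(N) > w_N(\sigma)$ for every non-empty multicurve $\sigma$. In particular,
\[ \omega(N) > \omega_\infty(N) \qquad \text{and} \qquad \omega(N) > h/2. \]
\end{proposition}

\begin{proof}
The last two inequalities follow from the first, by Lemma \ref{lem:upper}, and by taking $\sigma$ to be a pants decomposition. Among the multicurves which maximize $w_N$, let $\sigma$ be one with as many components as possible, and write $w = w_N(\sigma)$. We must show that $\omega(N) > w$.

In what follows $Z$ runs over the components of $S \setminus \sigma$ which are not pairs of pants. There are at most $2g-2$ of these, and there may be none. By Lemma \ref{lem:upper} applied to $Z$, and by \eqref{eq:nested} and the choice of $\sigma$,
\[ \omega_\infty(N_Z) \le \omega(N_Z) + \max_{\beta \subset Z} \big( w_N(\sigma \cup \beta) - w_N(\sigma) \big) < \omega(N_Z). \]
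The statement does not involve the basepoint, so we may take $o \in U_\sigma$, and use $o_Z = \pi_Z(o)$ as the basepoint of $\T(Z)$. Apply Lemma \ref{lem:thick paths} to each $N_Z$, with $\theta = 1/4g$. This gives sets $E_Z(R) \subset \G_Z$, and we let $\rho$ be the largest of the corresponding constants. Let $R$ be a large integer, let $0 < \mu < 1/4$, and set $m = \lfloor \mu R \rfloor$. The constants $C$ below do not depend on $R$ or $\mu$.

We now construct sequences $b = (b_0, \ldots, b_m)$ in $\G_\sigma$, by making three choices.

\begin{itemize}
\item Choose $a = (a_Z) \in \prod_Z E_Z(R)$. Fix, for each $a$, paths from $o_Z$ to $a_Z o_Z$ as in Lemma \ref{lem:thick paths}. For a set of times of measure at least $R/2$, all of these paths are within $\rho$ of their orbits. So we may fix a set $I(a) \subset \{1, \ldots, R-1\}$ of $\lfloor R/3 \rfloor$ integers, and elements $q_j \in \prod_Z \G_Z$ for $j \in I(a)$, such that the $Z$-component of $q_j$ sends $o_Z$ to within $\rho + 1$ of the position of the path in $\T(Z)$ at time $j$. Set $q_0 = 1$ and $q_R = a$.

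\item Choose $j_1 < \cdots < j_m$ in $I(a)$. Set $j_0 = 0$, $j_{m+1} = R$, $r_i = j_{i+1} - j_i$ and $n_i = \lfloor e^{r_i} \rfloor$. Each component of $q_{j_i}^{-1} q_{j_{i+1}}$ moves its basepoint by at most $r_i + 2 \rho + 2$.

\item For $0 \le i \le m$, choose $b_i \in \G_\sigma$ with $p(b_i) = q_{j_i}^{-1} q_{j_{i+1}}$, and with
\[ n_i \le t_\alpha(b_i o) - t_\alpha(o) < 2 n_i \quad \text{for all } \alpha \in \sigma. \]
The kernel of $p$ translates the twist coordinates by $\Z^{|\sigma|}$, so there are exactly $n_i^{|\sigma|}$ choices for $b_i$.
\end{itemize}

For each $a$, the number of ways of making the last two choices is at least
\[ M = \binom{\lfloor R/3 \rfloor}{m} \, 2^{-|\sigma|(m+1)} e^{|\sigma| R}. \]
For $\g \in \G_\sigma$, let $\nu(\g)$ be the number of ways of making all three choices so that $b_0 b_1 \cdots b_m = \g$. For a quotient $Q$ of $\G$ or of $\G_\sigma$, write $\| \nu ; Q \|$ for the norm of convolution on $\ell^2(Q)$ by the push-forward of $\nu$. We estimate $\| \nu ; \G/N \|$ from above and from below.

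The points $\pi_\alpha(o)$ and $\pi_\alpha(b_i o)$ have the same height, so the distance between them is within $C$ of $r_i$. By Theorem \ref{thm:minsky}, $|b_i|$ is also within $C$ of $r_i$. The sequence $b$ therefore determines each $r_i$ up to a bounded number of possibilities, and it determines $a = p(b_0 \cdots b_m)$. Apply Lemma \ref{lem:insert}(1), with $v$ a curve of $\sigma$ and $L = 1$. It follows that at most $C^{m+1}$ sets of choices give the same element $\Phi(b)$. This element satisfies $|\Phi(b)| \le R + C(m+1)$, and it has the same image in $\G/N$ as $b_0 \cdots b_m$. Therefore
\begin{equation} \label{eq:above}
\| \nu ; \G/N \| \le C^{m+1} \, \| \sA_{R + C(m+1)} \|_N.
\end{equation}

Let $P$ be the group generated by the elements of $N$ supported in the subsurfaces $Z$, and let $P^+ = P \cdot \ker p$. Both are normal in $\G_\sigma$, the quotient $P^+ / P$ is abelian, and $\G_\sigma / P^+ = \prod_Z \G_Z / N_Z$. The function $\nu$ is supported in $\G_\sigma$, and $P \subset N \cap \G_\sigma$, so by Lemma \ref{lem:kesten},
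\[ \| \nu ; \G/N \| = \| \nu ; \G_\sigma / (N \cap \G_\sigma) \| \ge \| \nu ; \G_\sigma / P \| = \| \nu ; \G_\sigma / P^+ \|. \]
The push-forward of $\nu$ under $p$ is at least $M$ at each point of $\prod_Z E_Z(R)$, so
\begin{equation} \label{eq:below}
\| \nu ; \G/N \| \ge M \prod_Z \| \sA_{E_Z(R)} \|_{N_Z}.
\end{equation}

Combine \eqref{eq:above} and \eqref{eq:below}, take logarithms, divide by $R$, and let $R$ tend to infinity. Using $\binom{n}{m} \ge (n/m)^m$, and Lemmas \ref{lem:discrete}(1) and \ref{lem:thick paths}, we obtain
\[ w + \mu \log \frac{1}{3 \mu} \le \omega(N) + C \mu. \]
As $C$ does not depend on $\mu$, we may choose $\mu$ with $\log (1/3\mu) > C$, and this gives $\omega(N) > w$.
\end{proof}

\section{Asymptotics} \label{sec:asymptotics}

In this section we prove Theorems \ref{thm:generic}, \ref{thm:recurrence} and \ref{thm:closed}. Let $N$ be an infinite normal subgroup, and write $\omega = \omega(N)$. By Proposition \ref{prop:gap}, all the results of Section \ref{sec:operators} apply to $N$.

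For $x, y \in \T$, write $\dc(x,y)$ for the distance in $\CC$ between shortest curves on $x$ and $y$. By Masur and Minsky \cite{mm}, we have $\dc(x,y) \le C d(x,y) + C$, and Teichm\"uller geodesics do not backtrack in $\CC$, that is,
\begin{equation} \label{eq:reverse}
\dc(x,y) + \dc(y,z) \le \dc(x,z) + C \quad \text{for } y \in [x,z].
\end{equation}
We first identify $\omega$ with the critical exponent.

\begin{proposition} \label{prop:exponent}
For each coset $X$ of $N$ we have $\frac{1}{r} \log \# X_r \to \omega$, and so $\delta(N) = \omega$. Furthermore, for each $\eta > 0$ there is a constant $C_\eta$, independent of $X$, such that $\# X_r \le C_\eta e^{(\omega + \eta) r}$ for all $r \ge 0$.
\end{proposition}

\begin{proof}
The upper bound holds as $\# X_r \le \| \sA_r \|_N \le C \| \sB_{r+2} \|_N$. For the lower bound it suffices to consider $X = N$. Fix $R \ge 1$. The number of sequences $b \in \G_R^{m+1}$ whose product lies in $N$ is a diagonal matrix coefficient of $\sA_R^{m+1}$ on $\ell^2(\G/N)$. As $\sA_R$ is a symmetric convolution operator, the $(m+1)$-st root of this number tends to $\| \sA_R \|_N$ as $m$ tends to infinity through odd values \cite{kesten}. For these sequences $\Phi(b)$ lies in $N$, and $|\Phi(b)| \le (m+1)(R+C)$. By Lemma \ref{lem:insert}(1), $\Phi$ is at most $(CR)^m$-to-one on them. Therefore
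\[ \liminf_{r \to \infty} \frac{1}{r} \log \# N_r \ge \frac{ \log \| \sA_R \|_N - \log (CR) }{R + C}, \]
and the right hand side tends to $\omega$ as $R$ tends to infinity, by Lemma \ref{lem:thick paths}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recurrence}]
Let $\e$ and $\kappa$ be given by Proposition \ref{prop:thin paths} for $\theta/2$. Let $E$ be the set of $\g \in \G_r$ for which $[o, \g o]$ spends time at least $\theta r$ in the $\e$-thin part. If $r \ge 2$ and $\g \in E$, then $\sB_{r+2}^{\theta/2, \e} = 1$ on $B(o,1) \times B(\g o, 1)$. By Lemma \ref{lem:discrete}(1),
\[ \# (E \cap X) \le \| \sA_E \|_N \le C e^{(\omega - \kappa) r}. \]
The theorem follows from Proposition \ref{prop:exponent}, after replacing $\kappa$ by $\kappa/2$.
\end{proof}

We will use the following two results, which show that mostly thick geodesics behave as in a hyperbolic space.

\begin{theorem}[{Dowdall, Duchin and Masur \cite[Theorems A and 3.10]{ddm}}] \label{thm:ddm}
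For each $\e > 0$ there are $L, D, \lambda > 0$ with the following properties. Let $[x', y']$ be a subsegment of a geodesic $[x,y]$, of length at least $L$, at least half of which is $\e$-thick. Then $\dc(x', y') \ge \lambda \, d(x', y')$, and for every $z \in \T$, some point of $[x', y']$ lies within $D$ of $[x,z] \cup [y,z]$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\e$ be given by Theorem \ref{thm:recurrence} for $\theta = 1/32$, and let $L$, $D$ and $\lambda$ be given by Theorem \ref{thm:ddm}. Discarding an exponentially small proportion of $X_r$, we need only consider those $\g$ with $r/2 \le |\g| \le r$ for which $[o, \g o]$ spends time less than $r/32$ in the $\e$-thin part. Every subsegment of $[o, \g o]$ of length at least $r/16$ is then at least half thick. Suppose that such an element has $\tau(\g) \le \lambda r / 8$, and that $r$ is large. We will show that $\g$ is conjugate to a much shorter element.

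Let $l = |\g|$, let $z \colon [0,l] \to \T$ parametrize $[o, \g o]$, and let $\Delta = \dc(o, \g o)$. Our assumptions are unchanged if we replace $\g$ by $\g^{-1}$, and $X$ by $X^{-1}$, which exchanges the two halves of the geodesic. So by \eqref{eq:reverse} we may assume that $\dc(o, z(l/2)) \le \Delta/2 + C$. For $t \le l/4$ we have $\dc(z(t), z(l/2)) \ge \lambda r/8$, by Theorem \ref{thm:ddm}, and so \eqref{eq:reverse} gives
\begin{equation} \label{eq:near}
\dc(o, z(t)) \le \Delta/2 - \lambda r/8 + C.
\end{equation}
Let $\Pi = \frac12 ( \dc(o, \g o) + \dc(o, \g^{-1} o) - \dc(\g o, \g^{-1} o) )$. As $\CC$ is hyperbolic, we have the standard estimate $\tau(\g) \ge \Delta - 2 \Pi - C$. By \eqref{eq:reverse} and the triangle inequality, every $y \in [\g o, \g^{-1} o]$ satisfies
\begin{equation} \label{eq:far}
\dc(o, y) \ge \Pi - C \ge \Delta/2 - \lambda r / 16 - C.
\end{equation}
Comparing \eqref{eq:near} and \eqref{eq:far}, we see that for large $r$ no point $z(t)$ with $t \le l/4$ lies within $D$ of $[\g o, \g^{-1} o]$.

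Divide $z([l/8, l/4])$ into segments of length between $L$ and $2L$. One of them is at least half thick. By Theorem \ref{thm:ddm}, applied to the triangle with vertices $o$, $\g o$ and $\g^{-1} o$, it contains a point $x = z(t)$ within $D$ of a point $x' \in [o, \g^{-1} o]$. Then $\g x'$ lies on $[o, \g o]$, and its distance from $\g o$ is within $D$ of $t$, so $d(x, \g x) \le l - 2t + 2D$. The point $x$ is within $2L$ of the $\e$-thick part, so it is a bounded distance from some orbit point $uo$. Rounding $t$ up to an integer, we have
\[ \g = u \g' u^{-1}, \qquad |u| \le t + C, \qquad |\g'| \le r - 2t + C, \qquad r/16 \le t \le r/4 + 1. \]
Given $t$, there are at most $C e^{ht}$ possibilities for $u$, by \cite{abem}. Given $u$, the element $\g'$ lies in one of the two cosets $u^{-1} X^{\pm 1} u$ of $N$. Recall from Proposition \ref{prop:gap} that $2 \omega > h$. By Proposition \ref{prop:exponent}, the number of such $\g$ is therefore at most
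\[ C_\eta \sum_{t \ge r/16} e^{ht} e^{(\omega + \eta)(r - 2t)} \le C'_\eta \, e^{(\omega + \eta) r - (2 \omega - h) r / 16}. \]
For small $\eta$ this is an exponentially small proportion of $\# X_r$. The theorem follows for any sufficiently small $\kappa \le \lambda/8$.
\end{proof}

We now count closed geodesics. For the upper bound, the point is that a geodesic deep in the thin part has many lifts near a given point of $\T$, and this compensates for the small volume of its neighbourhood in the quotient.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
By Proposition \ref{prop:exponent} we must show that $\frac1r \log c_N(r) \to \omega$. By Theorem \ref{thm:generic}, for large $r$ at least half of the elements $\g \in N_r$ satisfy $L_0 \le \dc(v, \g v) \le Cr$. The pseudo-Anosov elements $f \g$ of Lemma \ref{lem:insert}(2) lie in $N_{r+C}$, and the logarithm of the dilatation is the translation length on $\T$. So $c_N(r + C) \ge \# N_r / Cr$, which gives the lower bound.

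For the upper bound, let $\g$ be pseudo-Anosov with dilatation at most $e^r$, and let $x$ lie on its axis. Then $x$ is $\e_0 e^{-hr}$-thick. Otherwise, by Wolpert's inequality, there would be a curve $\alpha$ such that $\alpha, \g \alpha, \ldots, \g^{3g-3} \alpha$ all have length at most $\e_0$ on $x$. Two of these would coincide, which is impossible.

By Bers' theorem, every point of $\T$ is $\G$-equivalent to one whose Fenchel--Nielsen coordinates, for one of finitely many pants decompositions, have bounded lengths and have twists in $[0,1]$. By Theorem \ref{thm:minsky}, two such points are a bounded distance apart if their lengths agree up to a factor of two. So there are a constant $\rho$, and a set of at most $C(1+r)^{3g-3}$ points $x_i$, such that every class counted by $c_N(r)$ has a representative whose axis passes within $\rho$ of some $x_i$. Let $c_i$ be the number of classes obtained from $x_i$.

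Let $M_i = \{ u \in \G : d(x_i, u x_i) \le 2 \}$, and let $r' = r + 2 \rho + 4$. If the axis of $\g$ passes within $\rho$ of $x_i$, and $u \in M_i$, then $u^{-1} \g u$ moves $x_i$ by at most $r'$. If $u, u' \in M_i$ give the same conjugate, then $u' u^{-1}$ commutes with $\g$, and translates its axis by at most $2 \rho + 4$. The number of such elements is bounded independently of $\g$, as finite subgroups of $\G$ have bounded order, and dilatations on $S$ are bounded away from one. Therefore
\[ c_i \cdot \# M_i \le C \, \# \{ \g \in N : d(x_i, \g x_i) \le r' \}. \]
Let $\phi = \sum_{\g \in N} 1_{B(\g x_i, 1)}$. On $B(x_i, 1)$ we have $\phi \le \# M_i$, so in $L^2(N \backslash \T)$,
\[ \| \phi \|^2 \le C \, \# M_i, \qquad \# \{ \g \in N : d(x_i, \g x_i) \le r' \} \le C \langle \sB_{r'+2} \phi, \phi \rangle. \]
These inequalities give $c_i \le C \| \sB_{r'+2} \|_N$. Summing over $i$, we obtain $c_N(r) \le C (1+r)^{3g-3} \| \sB_{r'+2} \|_N$, as required.
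\end{proof}

\section{A subgroup with many reducible elements} \label{sec:example}

In this section we prove Theorem \ref{thm:example}. We first find a finitely generated reducible group whose Poincar\'e series converges at its critical exponent, but only just.

\begin{lemma} \label{lem:convergent}
There are a finitely generated torsion-free subgroup $P < \G$ which fixes a curve, and a number $s_0 > 0$, such that
\[ \sum_{\g \in P} e^{-s_0 |\g|} < \infty, \qquad \sum_{\g \in P} (1 + |\g|)^3 e^{-s_0 |\g|} = \infty. \]
\end{lemma}

\begin{proof}
Let $G < SL(2, \Z)$ be a free group of rank three with no parabolic elements. It acts convex cocompactly on the Teichm\"uller space $\HH$ of the punctured torus. For $a \in G$ write $|a|$ for the displacement of a basepoint in $\HH$, and let $\delta_0 > 0$ be the critical exponent of $G$. Convex cocompactness implies that $|a|$ is coarsely comparable to word length, that $|ab| \ge |a| + |b| - C$ whenever the product $ab$ is reduced, and that $\# G_r \ge e^{\delta_0 r}/C$ \cite{sullivan}. Let $G'$ be the commutator subgroup. As $G / G' = \Z^3$, a theorem of Rees \cite{rees} on abelian covers of convex cocompact groups gives
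\begin{equation} \label{eq:rees}
\sum_{k \in G'} e^{-\delta_0 |k|} < \infty.
\end{equation}

Choose two disjoint one-holed tori in $S$, and let $\sigma$ consist of their boundary curves. Lifting a free basis of $G$ to mapping classes supported in each torus gives an embedding of $G \times G$ in $\G_\sigma$. Let
\[ P = \{ (a,b) \in G \times G : a^{-1} b \in G' \}, \qquad s_0 = 2 \delta_0. \]
If $a_1, a_2, a_3$ is the basis, then $P$ is generated by the elements $(a_i, a_i)$ and $([a_i, a_j], 1)$. Convergence of the series does not depend on the basepoint, so take $o \in U_\sigma$. By Theorem \ref{thm:minsky}, multiplying $\g \in G \times G$ on the right by a generator changes the twist coordinates of $\g o$ about $\sigma$ by a bounded amount. The distances in the factors $\HH$ belonging to $\sigma$ are therefore at most logarithmic in word length, and $|(a,b)|$ is within a bounded distance of $\max(|a|, |b|)$.

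Given $(a,b) \in P$, let $u$ be the longest common prefix of $a$ and $b$. Write $a = u a'$ and $b = u b'$, so $k = a'^{-1} b'$ is a reduced product lying in $G'$. Then
\[ 2 \max(|a|, |b|) \ge 2 |u| + |k| + \big| |a'| - |b'| \big| - C. \]
For fixed $k$, moving the point at which $k$ is split by $j$ letters changes $|a'| - |b'|$ by at least $j/C - C$. So the sum of $e^{-\delta_0 | |a'| - |b'| |}$ over all splittings of $k$ is bounded, and
\[ \sum_{\g \in P} e^{-s_0 |\g|} \le C \sum_{u \in G} e^{-2 \delta_0 |u|} \sum_{k \in G'} e^{-\delta_0 |k|}, \]
which is finite by \eqref{eq:rees}.

For $r \ge 1$ the set $G_r$ meets at most $C r^3$ cosets of $G'$, so the Cauchy--Schwarz inequality gives $\# P_{r+C} \ge e^{s_0 r} / C r^3$. If the second series converged, then $r^3 e^{-s_0 r} \# P_r$ would tend to zero, by dominated convergence, which is a contradiction.
\end{proof}

Fix a pseudo-Anosov element $f$, let $E(f)$ be the maximal virtually cyclic subgroup containing it, and let $A = E(f) o$. By Minsky \cite{minsky2}, $A$ is contracting: geodesics which stay sufficiently far from $A$ have uniformly bounded nearest point projections to $A$. We will use the following case of the fellow travelling property of admissible paths, see Yang \cite[Section 2]{yang1} and \cite[Section 2.3]{yang2}. Suppose that $P$ is a subgroup with $P \cap E(f) = 1$, and that $Po$ has bounded projection to $A$. Then there are $n_0$ and $C_0$ such that every product
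\[ \g = p_0 f^{n_1} p_1 \cdots f^{n_m} p_m, \]
with $p_i \in P$, $p_i \ne 1$ for $0 < i < m$, and $|n_i| \ge n_0$, satisfies
\begin{equation} \label{eq:additive}
|\g| \ge \sum_i |p_i| + \sum_i |f^{n_i}| - C_0 m.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $P$ and $s_0$ be given by Lemma \ref{lem:convergent}. Every element of $E(f)$ is periodic or pseudo-Anosov, so $P \cap E(f) = 1$. If $Po$ had unbounded projection to $A$, then by contraction there would be geodesics $[o, \g o]$, with $\g \in P$, passing uniformly close to points of $A$ arbitrarily far from $o$, and so arbitrarily far from $o$ in $\CC$. This contradicts \eqref{eq:reverse}, as $P$ fixes a curve. So \eqref{eq:additive} holds.

Let $H$ be generated by $P$ and $f^n$, where $n \ge n_0$ is chosen below. Then $H$ is finitely generated, and $f^n$ is independent of its conjugates by non-trivial elements of $P$. Set $t_0 = \max(1, 3/s_0)$. For $s_0 \le s \le s_0 + 1$ the function $\chi_s(t) = (t_0 + t)^3 e^{-st}$ is decreasing on $[0, \infty)$, and for $X \subset \G$ we define
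\begin{equation} \label{eq:series}
W_s(X) = \sum_{\g \in X} \chi_s(|\g|) = \int_0^\infty - \chi_s'(t) \, \# X_t \, dt.
\end{equation}
By Lemma \ref{lem:convergent}, $W_s(P)$ is finite for $s > s_0$, and tends to infinity as $s$ decreases to $s_0$. Set
\[ Q = \sum_{\g \in P} e^{-s_0 |\g|}, \qquad q = e^{(s_0+1) C_0} \sum_{j \ne 0} \chi_{s_0}(|f^{nj}|), \]
and choose $n$ large enough that $Qq < 1$. Every $\g \in H$ is a product of the form above, with each $n_i$ a non-zero multiple of $n$. If its $2m+1$ factors have lengths $l_j$, then the triangle inequality and \eqref{eq:additive} give
\[ \chi_s(|\g|) \le (2m+1)^2 \, e^{s C_0 m} \Big( \sum_j (t_0 + l_j)^3 \Big) \prod_j e^{-s l_j}. \]
Summing over all such products, and using $e^{-st} \le \chi_s(t)$, we obtain
\[ W_s(H) \le W_s(P) \sum_{m \ge 0} (2m+1)^3 (Qq)^m = C_1 W_s(P), \]
where $C_1$ does not depend on $s$.

Suppose that $\# P_t \le \# H_t / 2 C_1$ for all large $t$. Then \eqref{eq:series} gives
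\[ W_s(P) \le C + W_s(H) / 2 C_1 \le C + W_s(P)/2, \]
with $C$ independent of $s$, so $W_s(P)$ stays bounded as $s$ decreases to $s_0$, a contradiction. Therefore $\limsup \# P_r / \# H_r \ge 1 / 2C_1$. Every element of $P$ is reducible, so this proves the theorem.
\end{proof}

\end{document}
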